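\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hol}{\mathfrak{hol}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\stm}[2]{\vskip 0.3cm\noindent{\bf #1} \emph{#2}\vskip 0.2cm}
\begin{document}

\title{\bf Uniformization of Compact Hermitian Manifolds with Nonnegative Bisectional Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract } We extend Mok's uniformization theorem to
compact Hermitian manifolds of nonnegative bisectional curvature, with
no assumption on the Ricci form. The universal cover is a quotient by
$\C^l$ of the product of a complex homogeneous manifold and $l$
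punctured vector spaces. In the simply connected case we obtain a
complete classification, which includes non-homogeneous manifolds. This
answers a question of Ustinovskiy. The proof builds on the maximum
principle and holonomy argument of Gu \cite{Gu}.

\begin{center}{\large\bf 1. Introduction}\end{center}

Let $(M^n,h)$ be a compact connected Hermitian manifold whose Chern
connection has nonnegative holomorphic bisectional curvature. If the
curvature is positive, then $M$ is a projective space by Mori's theorem
\cite{Mori}; the K\"ahler case is also due to Siu and Yau \cite{SY}. If
$h$ is K\"ahler, Mok \cite{Mok} proved that the universal cover is the
product of $\C^k$ and a compact Hermitian symmetric space. Without the
K\"ahler condition there are many more examples, among them all compact
complex homogeneous manifolds \cite{DPS} and the diagonal Hopf surfaces
\cite{Yang}. Ustinovskiy conjectured that only flag manifolds occur
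when the Chern--Ricci form is positive, and asked for the structure of
$M$ when it is not \cite[Question 1.4]{U3}. We answer this question.

By a \emph{weighted space} we mean $\C^{q+1}\setminus\{0\}$, $q\geq1$,
with the action of $\C$ given by
$$t\cdot z=(e^{w_0t}z_0,\dots,e^{w_qt}z_q),\qquad w_k>0,\quad \sum w_k=1.$$
The weights need not be rational. A \emph{flag manifold} is a rational
homogeneous projective manifold, possibly a point. The actions by which
we divide below are free and proper modulo a discrete kernel.

\stm{Theorem 1.1}{Let $(M,h)$ be a compact Hermitian manifold of
nonnegative bisectional curvature. Then there are weighted spaces
$W_1,\dots,W_l$, $l\geq0$, and a simply connected complex homogeneous
manifold $Y$ with a holomorphic action of $\C^l$, such that the
universal cover of $M$ is biholomorphic to the diagonal quotient
$$(Y\times W_1\times\cdots\times W_l)/\C^l.\eqno(1.1)$$
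Moreover, $Y$ fibers over a flag manifold $F$, and the fibers are the
orbits of a locally free action of a solvable complex Lie group $B$.
The action of $\C^l$ on $Y$ commutes with $B$ and preserves each fiber.}

Besides the K\"ahler case, the Chern-flat case was settled by Boothby
\cite{Bo} and the case of surfaces by Yang \cite{Yang}. Recently J. Li
\cite{Li} treated Vaisman manifolds, using the Sasakian theorem of He
and Sun \cite{HS}. For general metrics, the closest result is that of
Ustinovskiy \cite{U3}: after a small deformation of the metric, the
kernel of the Chern--Ricci form is generated by an isometric action of a
complex Lie group on the universal cover.

Theorem 1.1 does not say which noncompact manifolds (1.1) have compact
quotients. For simply connected $M$ we have an exact answer.

\stm{Theorem 1.2}{A compact simply connected complex manifold admits a
Hermitian metric of nonnegative bisectional curvature if and only if it
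has the form (1.1), where $Y$ is a homogeneous principal bundle over a
flag manifold with connected abelian complex structure group $A$, and
$\C^l$ acts on $Y$ through a holomorphic homomorphism $\C^l\to A$.}

For example, take $Y=A=\C$, $l=2$ and the homomorphism
$t_2-\sqrt{-1}\,t_1$. This gives complex structures on
$S^{2q_1+1}\times S^{2q_2+1}$ studied by Loeb and Nicolau \cite{LN}.
For very general weights they have no nonconstant meromorphic functions,
so they are not homogeneous \cite{Ti}. Thus the factors $W_j$ cannot be
omitted.

Our method comes from Gu's proof \cite{Gu} of Mok's theorem. Gu runs the
flow for a short time, shows by the maximum principle of Brendle and
Schoen \cite{BS} that the zero set of the bisectional curvature is
parallel, and concludes from Berger's list of holonomy groups.
Ustinovskiy \cite{U1,U2} carried the first two steps over to Hermitian
metrics. The connection that appears there is neither metric nor
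torsion-free, so Berger's list does not apply. We show that its holonomy
algebra is the linear isotropy of a transitive Lie algebra of
holomorphic vector fields, and use Cartan's list of primitive Lie
algebras instead. A second application of the maximum principle, to
closed $(1,1)$-forms, replaces the splitting theorem of Howard, Smyth
and Wu \cite{HSW}. The factors $W_j$ are identified by the orbifold
version of Mori's theorem due to C. Li and Zhou \cite{LZ}, which is used
only in Claim 6.

\begin{center}{\large\bf 2. The Proof of the Main Theorem}\end{center}

\noindent{\bf Proof of Theorem 1.1.} Write $T$ for the holomorphic
tangent bundle, $\nabla$ for the Chern connection, and $R,\tau,\rho$ for
its curvature, torsion and first Ricci form. For $\xi\in T_x$ and
$p\in T_x^*$ with metric dual $p^\sharp$, put
$u(\xi,p)=p(R(\xi,\bar\xi)p^\sharp)$. Every holomorphic $1$-form
$\theta$ satisfies
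$$\partial\bar\partial|\theta|^2(\xi,\bar\xi)=|\nabla_\xi\theta|^2+u(\xi,\theta).\eqno(2.1)$$
We call a Hermitian holomorphic bundle \emph{semipositive} if the
squared norm on its dual is plurisubharmonic, and \emph{positive} if
this holds strictly off the zero section. These are the notions of
Griffiths, and they pass to quotients. Our hypothesis $u\geq0$ says that
$T$ is semipositive.

Let $D=\nabla-\tau$ be the torsion-twisted connection. Thus
$D^{0,1}=\bar\partial$ and $D_v\xi=\nabla_\xi v+[v,\xi]$ for sections of
$T$. By \cite[Section 3]{U3}, its curvature has the components
$$R^D(\zeta,\bar\eta)\xi=R(\xi,\bar\eta)\zeta,\qquad
R^D(\zeta,\eta)\xi=(\nabla_\xi\tau)(\zeta,\eta).\eqno(2.2)$$
Unless otherwise stated, ``parallel'' refers to $D$.

Starting from $h$, run the Hermitian curvature flow
$$\partial_tg_{i\bar j}=-g^{a\bar b}R_{a\bar bi\bar j}
-\tfrac12g^{a\bar b}g^{c\bar d}\tau_{ac\bar j}\overline{\tau_{bd\bar i}}.$$
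By \cite{U1}, the condition $u\geq0$ is preserved, and for $t>0$ the
zero set of $u$ in $T\oplus T^*$ is invariant under parallel transport.
By \cite[Section 1]{U2}, up to first derivatives of $u$,
$$\partial_tu=\Delta^Du+u^\#+\sum_{\mu,\nu}|p(R(\xi,\bar e_\mu)e_\nu)|^2
+\tfrac12\sum_{\mu,\nu}|p((\nabla_\xi\tau)(e_\mu,e_\nu))|^2.$$
Here $\{e_\mu\}$ is a unitary frame, $\Delta^D$ is the horizontal
Laplacian, and $u^\#$ is Mok's quadratic term, which is nonnegative at
the zeros of $u$ \cite{Mok,U1}. So both sums vanish at a zero with $t>0$.

Fix a small $t>0$ and lift $g=g(t)$ to the universal cover $X$. The flow
is a strictly parabolic analytic system, so $g$ is real analytic in
holomorphic coordinates \cite{Fr}. Let $\hol\subset{\rm End}\,T$ be the
complex span of the holonomy algebra of $D$. The preceding paragraph,
(2.2) and the Ambrose--Singer theorem give
$$u(\xi,p)=0\quad\Longrightarrow\quad p(\hol\cdot\xi)=0,\eqno(2.3)$$
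and the converse follows from (2.2).

A \emph{parallel foliation} is an integrable parallel complex subbundle
$\cE\subset T$. It is automatically holomorphic. In coordinates
$(z^a,y^\alpha)$ in which a holomorphic foliation has the leaves
$z={\rm const}$, being parallel means that
$$\partial g^{a\bar k}/\partial y^\alpha=0\quad\hbox{for all }a,\alpha,k.\eqno(2.4)$$
Hence the quotient metric on $N=T/\cE$ is \emph{basic}, that is, locally
pulled back from the leaf space. Also, the splitting
$T=\cE\oplus\cE^\perp$ is holomorphic along each leaf. In particular the
tangent bundle of a leaf is semipositive.

\stm{Claim 1.}{There is a simply connected solvable complex Lie group
$B$, generated by parallel vector fields and acting locally freely by
holomorphic isometries, such that $X=B\cdot X_0$ for a compact set
$X_0$. Its orbit foliation $\cB$ is the kernel of a closed
$(1,1)$-form $\omega\geq0$.}

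By (2.3), $\cF=\ker\rho$ is spanned by the parallel vector fields. These
generate a locally free, holomorphic and isometric action of a simply
connected complex Lie group $H$ \cite[Section 3]{U3}. Let $\overline H$
be the closure of its image in the isometry group. We first show that
$X/\overline H$ is compact. We may assume $\cF\neq T$.

Let $\omega_\cF$ be the fundamental form of $g|_\cF$, extended by zero
on $\cF^\perp$, and put $\omega_0=\omega_\cF+\rho$. Let $e^\phi$ be the
ratio of the volume forms of $g$ and $\rho$ on $T/\cF$. Both $\omega_0$
and $\phi$ are $H$-invariant and descend to $M$. By Gill's theorem
\cite{Gill}, the solution of
$$\partial_s\varphi=\log\frac{(\omega_0+\ddb\varphi)^n}{\omega_0^n}-\phi,\qquad\varphi(0)=0,$$
exists for all time and, after normalization, converges smoothly to a
function for which the right side is constant. The flow is $H$-invariant,
by the maximum principle for bounded solutions on $X$. So in the limit
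$\rho'=\rho+\ddb\varphi$ is a K\"ahler form on the local leaf spaces of
$\cF$. Its Ricci form is that of the semipositive bundle $T/\cF$, hence
is nonnegative.

Give $X$ the metric $\omega_\cF+\rho'$, and suppose that $X/\overline H$
is noncompact. The deck group acts on it cocompactly, so it contains a
line. Pull the two Busemann functions $\beta_\pm$ back to $X$, with signs
such that $\beta_++\beta_-\geq0$. Shortest geodesics between
$\overline H$-orbits are orthogonal to $\cF$, and curves in a chain of
local leaf spaces lift horizontally with the same length. Hence
Laplacian comparison applies in the local leaf spaces, and $\beta_\pm$
are superharmonic there. As in Cheeger and Gromoll \cite{CG}, the
maximum principle gives $\beta_++\beta_-=0$, and Bochner's formula shows
that $\partial\beta_+$ is a nonzero basic holomorphic $1$-form, parallel
for the K\"ahler metric $\rho'$.

Take a $\rho'$-orthonormal basis $\theta_a$ of all such forms. Then
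$\sum|\theta_a|_g^2$ is a plurisubharmonic function on $M$, so it is
constant, and $\nabla\theta_a=0$ by (2.1). The field $v=\theta_1^\sharp$
is thus holomorphic, of constant length and orthogonal to $\cF$. Its
divergence $\delta$ with respect to $g$ is a trace of $\tau(v,\cdot)$,
so it is bounded. On the other hand,
$\bar v(\delta)=-\rho_{i\bar j}v^i\bar v^j\leq-c<0$. On an orbit
$\C\to X$ of $v$, Stokes' formula on the disc of radius $r$ gives
$r^2=O(r)$, which is absurd.

Thus $X/\overline H$ is compact, and the $H$-translates of a compact set
cover $X$. Let $\mathfrak b$ be a maximal solvable subalgebra of
${\rm Lie}\,H$, with basis $\zeta_1,\dots,\zeta_k$, and let $B$ be its
simply connected group. The image of $B$ in $H$ is cocompact, so
$X=B\cdot X_0$. The Ricci form of $T/\cB$ is
$$\rho_\cB=\rho+\ddb\log|\zeta_1\wedge\cdots\wedge\zeta_k|^2\geq0.$$
On an $H$-orbit this is the pull-back of a Fubini--Study form by
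$a\mapsto{\rm Ad}(a^{-1})\mathfrak b$. Since $\mathfrak b$ is its own
normalizer, the kernel on the orbit is $\cB$. So
$\omega=\rho+\rho_\cB$ has kernel $\cB$, and Claim 1 is proved.

\vskip 0.2cm
Consequently, $B$-invariant continuous functions attain their extrema,
$B$-invariant vector fields are complete, and the spaces of
$B$-invariant holomorphic tensors are finite-dimensional.

Next we construct local symmetries. For a holomorphic vector field $v$
put $A_v\xi=\nabla_\xi v$. Let $\cL$ be the sheaf of those $v$ for which
$A_v\in\hol$. In a small chart, extend $g^{k\bar m}(z,\bar z)$
holomorphically in $(z,\bar w)$. For fixed $w$ and $m$, we call
$g^{k\bar m}(z,\bar w)\,\partial/\partial z^k$ a \emph{coefficient
field}. At $z=w$ these fields span $T$ and have $A_v=0$.

\stm{Claim 2.}{$\cL$ is a sheaf of Lie algebras containing the
coefficient fields. Its sections commute with $B$ and preserve every
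parallel subbundle. The linear parts of the germs in $\cL_x$ that vanish
at $x$ form exactly $\hol_x$.}

The second sentence follows from $[v,\cdot\,]=D_v-A_v$. This identity
and (2.2) also give
$$\begin{aligned}
A_{[v,v']}&=D_vA_{v'}-D_{v'}A_v-[A_v,A_{v'}]-R^D(v,v'),\\
D_{\bar\eta}A_v&=-R^D(v,\bar\eta).
\end{aligned}\eqno(2.5)$$
So $\cL$ is closed under brackets, and $v\mapsto A_v$ mod $\hol$ is a
holomorphic differential operator. Its value on the coefficient fields
is holomorphic in $(z,\bar w)$ and vanishes for $z=w$. Hence it vanishes
identically.

On a small chart $U$, the $1$-jets of $\cL(U)$ generate a coherent
subsheaf of $J^1T$. It is invariant under $\cL(U)$, which spans $T$, so
it is a subbundle. At every point it contains the jets with $A_v=0$.
Therefore the $A_v$ span a subbundle $\mathfrak i\subset\hol$, and
$\mathfrak i_y$ is spanned by the $A_v(y)$ with $v(y)=0$. If $v(y)=0$
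and $A_{v'}(y)=0$, then (2.5) gives $D_{v'}A_v=-A_{[v,v']}$ and
$D_{\bar\eta}A_v=0$ at $y$. So $\mathfrak i$ is parallel. By (2.5)
again, it contains the curvature endomorphisms, and hence all their
covariant derivatives. These span the holonomy algebra of an analytic
connection \cite[II.10]{KN}. This proves Claim 2.

\vskip 0.2cm
Call $\cE$ \emph{maximal} if it is maximal among the parallel foliations
with $\cB\subset\cE\neq T$. Let $\pi$ denote the projection of $\cL$ to
vector fields on its local leaf spaces. We say that $\cE$ has
\emph{finite type} if $\pi(\cL_x)$ is finite-dimensional for some $x$,
and \emph{infinite type} otherwise.

\stm{Claim 3.}{Let $\cE$ be maximal of finite type. Then at each point
the values of $\cL(X)$ contain $\cE^\perp$. Moreover, $\cE$ is the
kernel of the differential of a holomorphic submersion onto a flag
manifold, and the fields of $\cL(X)$ project to this manifold.}

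The projections of the coefficient fields near $x$ span a
finite-dimensional space. So the image of $g^{-1}$ in
$N\otimes\overline T$ equals $\sum_{a=1}^ms_a\otimes\bar t_a$ near $x$,
where $(s_a)$ and $(t_a)$ are linearly independent families of
holomorphic sections. The number $m$ is the rank of the matrix of Taylor
coefficients of this tensor, which is locally constant by analyticity.
So such an expression exists near every point. It is unique up to
$GL_m(\C)$, and therefore $s_a$ and $t_a$ continue to all of $X$. By
Hermitian symmetry the $t_a$ are locally linear combinations of
coefficient fields, so $t_a\in\cL(X)$. For $p\in N^*$ we have
$p^\sharp=\sum\overline{p(s_a)}\,t_a$, which gives the first assertion.

For the second we use the construction of Tits \cite{Ti}. Let
$\mathfrak g$ be the Lie algebra of global basic holomorphic sections of
$N$. It is finite-dimensional, spans $N$, and contains the $s_a$ and
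$\pi(\cL(X))$. Let $\kappa(y)=\mathfrak g_y$ be the subalgebra vanishing
at $y$. Then $\kappa$ is an infinitesimally equivariant submersion into
an adjoint orbit in a Grassmannian. Its image is open, and it is compact
by Claim 1. So the image is the whole orbit, which is therefore a flag
manifold.

The coefficient fields project into $\mathfrak g$, so they preserve
$\ker d\kappa$. As $D_v=[v,\cdot\,]$ wherever $A_v=0$, this foliation is
parallel. Hence it is $\cE$ or $T$. In the latter case all
$\mathfrak g_y$ are equal, and thus zero. Then $\mathfrak g$ defines a
basic Maurer--Cartan form, which integrates to a $B$-invariant
submersion from $X$ to a simply connected complex Lie group of positive
dimension. Its image is compact and open, which is impossible. This
proves Claim 3.

\stm{Claim 4.}{Let $\cE$ be maximal of infinite type. Then $N$ has a
positive basic metric. If $\cE'_1,\dots,\cE'_k$ are maximal foliations
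different from $\cE$, then $\cE+\bigcap\cE'_i=T$.}

Fix $x$. Let $L$ be the closure of $\pi(\cL_x)$ in the formal vector
fields on $\C^q$, where $q={\rm rank}\,N$. Let $L_0$ be the subalgebra
vanishing at the origin.

Suppose that $V/\cE_x\subset N_x$ is invariant under the linear parts of
$L_0$. By Claim 2, $V$ extends to a parallel subbundle
$\mathcal V\supset\cE$. Let $\xi,\xi'$ be sections of $\mathcal V$, and
let $v,v'\in\cL_x$ have the same values at $x$. Since
$[\xi-v,\xi'-v']$ vanishes at $x$,
$$[\xi,\xi'](x)\equiv-[v,v'](x)\pmod V.$$
The right side vanishes if $v(x)\in\cE_x$. The Frobenius tensor of
$\mathcal V$ is invariant under the transitive sheaf $\cL$, so
$[\cE,\mathcal V]\subset\mathcal V$ everywhere. Thus $\mathcal V/\cE$ is
basic. If $V/\cE_x$ is the set of values of a subalgebra containing
$L_0$, the same argument shows that $\mathcal V$ is integrable. By the
maximality of $\cE$, it follows that $L_0$ is a maximal subalgebra of
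$L$.

We now use Cartan's classification \cite{GQS,Gl}: a closed, transitive,
infinite-dimensional Lie algebra of complex formal vector fields with
$L_0$ maximal consists, in suitable formal coordinates, of
\begin{itemize}
\item[(a)] all vector fields; or
\item[(b)] those preserving a volume form ($q\geq2$) or a symplectic
form, either exactly or up to a constant factor; or
\item[(c)] those preserving a contact distribution $C$ ($q\geq3$).
\end{itemize}
In each case there is a transitive, topologically simple closed ideal
$L_s$ that lies in every nonzero closed ideal.

Consider a nonzero null vector of the Levi form of $|p|^2$, at a
covector $p\neq0$ on the local leaf space. It is not vertical, so it has
the form $\theta_*\xi$, where $\xi\neq0$ and $\theta$ is a basic
holomorphic $1$-form with $\theta(x)=p$. Lift $\xi$ to $T_x$. By (2.1),
$\nabla_\xi\theta=0$ and $u(\xi,p)=0$. So (2.3) gives
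$$\xi(\theta(v))=p(A_v\xi)=0\quad\hbox{for all }v\in\cL_x.\eqno(2.6)$$
By continuity, $\xi(\theta(v))=0$ for all $v\in L$. In cases (a) and (b)
the linear parts of $L_0$ send $\xi$ onto $N_x$, which forces $p=0$. So
if (c) occurs at no point, the quotient metric is already positive.

If (c) occurs at one point, then $C$ extends to a basic parallel
subbundle of $N$, as above. Hence (c) occurs everywhere, with this $C$.
Now (2.6) for $v\in L_0$ gives $p|_C=0$. Let $\alpha$ be a local contact
form. If the derivative of $\theta|_C$ along $\xi$ also vanished, then
(2.6) would read $\xi(\phi\,\alpha(v))=0$ for a function $\phi$ with
$\phi(x)\neq0$. This is impossible, since $\alpha(v)$ is an arbitrary
formal function. So the Levi form of $|p|_C|^2$ is positive on every
nonzero null vector. By Claim 1, the form $|p|^2+\varepsilon|p|_C|^2$
defines a positive metric for a sufficiently small constant
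$\varepsilon>0$.

For the second assertion, let $\overline\cL$ be the closure of $\cL_x$
in the formal vector fields. Let $\pi_i:\overline\cL\to L^i$ be the
projection belonging to $\cE_i'$, and $I_i$ its kernel. All these
algebras are linearly compact, so continuous linear maps have closed
images, and the surjective ones are open.

Suppose that $\pi(I_i)=0$, so that $\pi$ factors through $L^i$. The
fields in $L^i$ vanishing to a sufficiently high order then map onto an
open subspace $U\subset L_0$. Choose $v\in\cL_x$ with
$v(x)\in\cE_i'\setminus\cE$. Since $\pi_iv$ vanishes at the origin,
$[\pi v,U]\subset U$. Hence all elements of $U$ vanish along the formal
integral curve of $\pi v$. Let $z$ be one of the standard coordinates
that is not constant on this curve. For large $m$, $U$ contains a field
$z^m\partial/\partial z'$ or the field with Hamiltonian $z^m$, according
to the case. This is a contradiction.

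So $\pi(I_i)\supset L_s$ for every $i$. Taking iterated brackets, we get
$\pi(\bigcap I_i)\supset L_s$. Evaluation at $x$ proves Claim 4.

\vskip 0.2cm
Let $\cH$ be the space of closed real $\cB$-basic $(1,1)$-forms on $X$
whose trace with respect to $g$ is constant.

\stm{Claim 5.}{Every closed real $\cB$-basic $(1,1)$-form $\alpha$ has a
representative $\alpha^h=\alpha+\ddb\varphi\in\cH$ with $\varphi$ basic.
Each maximal foliation $\cE$ is the kernel of a form
$\sigma_\cE\geq0$ in $\cH$. These forms span $\cH$, and the
intersection of the maximal foliations is $\cB$.}

We use the heat equation, as Ni and Tam \cite{NT} do for K\"ahler
metrics. Let $\phi_s$ be the bounded solution of
$\partial_s\phi=g^{k\bar m}\partial_k\partial_{\bar m}\phi$ with
$\phi_0={\rm tr}_g\alpha$. It is $B$-invariant. By the parabolic Harnack
inequality on $X_0$ and interior estimates, it converges exponentially
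and smoothly to a constant $c$. Put
$$\varphi_s=\int_0^s(\phi_r-c)\,dr,\qquad\sigma_s=\alpha+\ddb\varphi_s.$$
Then ${\rm tr}_g\sigma_s=\phi_s$ and
$\partial_s\sigma_s=\ddb\,{\rm tr}_g\sigma_s$. The limit as $s\to\infty$
is the required form $\alpha^h$.

Write $\nabla_i\partial_k=\Gamma^a_{ik}\partial_a$. Then
$D_k\partial_i=\Gamma^a_{ik}\partial_a$,
$\partial_ig^{a\bar m}=-g^{k\bar m}\Gamma^a_{ik}$, and the coefficients
of $u$ are
$R_{i\bar j}{}^{a\bar b}=\partial_i\partial_{\bar j}g^{a\bar b}
-g^{k\bar m}\Gamma^a_{ik}\overline{\Gamma^b_{jm}}$.
For a closed form $\sigma$, the product rule therefore gives
$$\begin{aligned}
\partial_i\partial_{\bar j}\,{\rm tr}_g\sigma
&=g^{k\bar m}\partial_k\partial_{\bar m}\sigma_{i\bar j}
+\partial_ig^{k\bar m}\partial_{\bar m}\sigma_{k\bar j}
+\partial_{\bar j}g^{k\bar m}\partial_k\sigma_{i\bar m}
+\partial_i\partial_{\bar j}g^{k\bar m}\sigma_{k\bar m}\\
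&=(\Delta^D\sigma)_{i\bar j}+R_{i\bar j}{}^{a\bar b}\sigma_{a\bar b}
+P_i^a\sigma_{a\bar j}+\overline{P_j^b}\,\sigma_{i\bar b},
\end{aligned}$$
where $\Delta^D=\frac12g^{k\bar m}(D_kD_{\bar m}+D_{\bar m}D_k)$ and
$P_i^a=\frac12g^{k\bar m}\partial_{\bar m}\Gamma^a_{ik}$.

When $\sigma\geq0$, the curvature term is nonnegative and the terms in
$P$ vanish on null vectors. The usual argument at the first null vector
of $\sigma_s+\varepsilon e^{Cs}g$ shows that $\alpha\geq0$ implies
$\alpha^h\geq0$. If $0\leq\sigma\in\cH$, then the function
$\psi(\xi)=\sigma_{i\bar j}\xi^i\bar\xi^j$ on $T$ locally satisfies
$\Delta^D\psi\leq C|d\psi|$. By the degenerate strong maximum principle
of \cite{BS}, its zero set is invariant under parallel transport. Since
$\sigma$ is closed, $\ker\sigma$ is a parallel foliation.

Suppose that $\alpha\geq0$ has parallel kernel. We have
$\alpha^h\geq\alpha$ at a minimum of $\varphi$ and $\alpha^h\leq\alpha$
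at a maximum. Both kernels being parallel, they are equal. In particular
$\ker\omega^h=\cB$. Every maximal $\cE$ is the kernel of such an
$\alpha$: take the pull-back of a K\"ahler form in Claim 3, or the Ricci
form of the positive metric in Claim 4. Put $\sigma_\cE=\alpha^h$.

Given a nonzero $\sigma\geq0$ in $\cH$, choose a maximal
$\cE\supset\ker\sigma$. Subtract the largest multiple of $\sigma_\cE$
that leaves $\sigma$ nonnegative. By Claim 1 the kernel grows at some
point, hence everywhere. By induction, $\sigma$ is a nonnegative
combination of the forms $\sigma_\cE$. Applying this to $\omega^h$, and
to $\sigma'+C\omega^h$ with $\sigma'\in\cH$ arbitrary, proves Claim 5.

\vskip 0.2cm
By Claim 4 there are only finitely many maximal foliations of infinite
type, say $\cE_1,\dots,\cE_l$. Let $\cE_0$ be the intersection of those
of finite type, or $T$ if there are none. Put $N_j=T/\cE_j$ and
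$q_j={\rm rank}\,N_j$. Claims 4 and 5 give
$$T/\cB=N_0\oplus N_1\oplus\cdots\oplus N_l,\eqno(2.7)$$
so the local leaf space of $\cB$ is the product of those of the $\cE_j$.
Finitely many of the maps of Claim 3 define a map $f_0$ with
$\ker df_0=\cE_0$. Since $\cL(X)$ spans $N_0$, the image of $f_0$ is open
in an orbit of a connected complex linear group. It is also compact, so
it is a flag manifold $F$.

\stm{Claim 6.}{For $1\leq j\leq l$, the holonomy pseudogroup of $\cE_j$
is holomorphically equivalent to that of the orbit foliation of a
weighted space $W_j=\C^{q_j+1}\setminus\{0\}$.}

Pulling back a foliation by a surjective submersion with connected
fibers does not change the equivalence class of its pseudogroup. We use
this to pass to a compact model, in the spirit of Haefliger and Salem
\cite{HaS}.

Let $I$ be the closure of the image of $B$ in the isometry group. It is
connected and solvable, so a maximal compact subgroup $K$ is a torus.
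The dense analytic subgroup $BK$ contains $[I,I]$, and hence contains
every compact subgroup. By Malcev's criterion \cite{Ma} it is closed, so
$I=BK$. By Abels' theorem \cite{Ab} there is a smooth equivariant map
from $X$ to the Euclidean space $I/K$. Its fiber $S$ is compact and
simply connected, and $X=B\times_{B'}S$, where the stabilizer $B'$ is
connected and acts on $S$ locally freely through $K$.

Let $\hat S\to S$ be the principal torus bundle whose Euler classes form
a basis of $H^2(S,\Z)$. Then $\hat S$ is simply connected and
$H^2(\hat S,\R)=0$. Since $S$ is simply connected, the action of $K$
lifts \cite{HY}. So $B'$ and the structure group give a locally free
action of an abelian Lie algebra $\mathfrak a$ on $\hat S$, contained in
a torus action. The maps
$X\leftarrow B\times S\to S\leftarrow\hat S$ identify the transverse
geometry of this action with that of $\cB$.

The orbit foliation on $\hat S$ is transversely K\"ahler and
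homologically orientable. So the Hodge decomposition and the
$\partial\bar\partial$-lemma hold for basic forms \cite{EK}. On (2.7),
take the product of a K\"ahler--Einstein metric on $F$ and the positive
metrics of Claim 4. Its second Ricci curvature is positive, so by
Bochner's formula and the maximum principle every basic holomorphic
$2$-form vanishes. By Claim 5, the map $\cH\to H^2_{\rm basic}$ is
therefore onto. It is injective by the $\partial\bar\partial$-lemma,
since a basic function with constant Laplacian is constant.

Choose a basis $\sigma_1,\dots,\sigma_r$ of $\cH$ with
$\sigma_j=\sigma_{\cE_j}$ for $j\leq l$ and with the remaining forms
basic for $\cE_0$. On $\hat S$, write $2\sigma_i=d\eta_i$, where
$\eta_i$ is made $\mathfrak a$-invariant by averaging. Each $\eta_i$ is
constant on the fields of $\mathfrak a$, and so defines an element of
$\mathfrak a^*$. These elements are independent, since a combination of
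the $\eta_i$ that vanishes on $\mathfrak a$ is basic. They also span.
Indeed, any element of $\mathfrak a^*$ comes from an invariant form
$\eta$, and $d\eta$ is basic. So $\eta-\sum c_i\eta_i$ is a basic form
plus some $d\phi$, and $d\phi$, being constant on $\mathfrak a$,
vanishes there.

Now give $\hat S$ the metric obtained by adding $\sum_{i\leq r}\eta_i^2$,
a metric pulled back from $F$, and the transverse K\"ahler metrics
$\sigma_1,\dots,\sigma_l$. Locally $\eta_i=dt_i+\alpha_i$, where
$\alpha_i$ is a form on the corresponding factor of the leaf space and
the $t_i$ are coordinates along the orbits. Thus the metric is locally a
product. By de Rham's theorem,
$$\hat S=S_0\times S_1\times\cdots\times S_l.$$
For $j\geq1$, $(S_j,\eta_j)$ is a compact simply connected Sasakian
manifold, and its Reeb foliation has the pseudogroup of $\cE_j$.

The positive metric on $N_j$ is a Hermitian metric on the contact
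distribution of $S_j$, invariant under the torus generated by the Reeb
field. It defines a basic metric for every nearby field in the Lie
algebra of this torus, and the curvature depends continuously on the
field. As in \cite{HS}, choose a nearby field that generates a circle.
The quotient of the cone $C(S_j)$ by the resulting action of $\C^*$ is a
simply connected projective orbifold with positive, hence ample, tangent
bundle.

By \cite[Theorem 1.3]{LZ}, a compact complex orbifold with ample
orbifold tangent bundle has a finite orbifold covering by a weighted
projective space. So our quotient is a weighted projective space, and
$C(S_j)$ is the $\C^*$-bundle of some $\cO(-k)$, $k\geq1$. Simple
connectedness gives $k=1$, so $C(S_j)=\C^{q_j+1}\setminus\{0\}$. The
torus preserves the weighted grading of the polynomial ring. Choosing
homogeneous generators that are eigenvectors makes its action diagonal.
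The weights of the original Reeb field are positive, since the radial
flow contracts to the vertex. After rescaling, their sum is $1$. This
proves Claim 6.

\vskip 0.2cm
Let $Z_j=\sum w_kz_k\,\partial/\partial z_k$ generate the action on
$W_j$, and put $\Omega=\iota_{Z_j}(dz_0\wedge\cdots\wedge dz_{q_j})$.
The action of $t\in\C$ multiplies $\Omega$ by $e^t$. Hence, for a
transversal $\Sigma\subset W_j$, the rule
$$(z,e^t\Omega|_\Sigma)\longmapsto t\cdot z$$
is a local biholomorphism from the nonzero canonical forms on $\Sigma$
to $W_j$. It is defined up to the action of $2\pi\sqrt{-1}\,\Z$, and it
is compatible with holonomy maps.

Let $\hat X$ be the universal cover of the $(\C^*)^l$-bundle over $X$
associated with $\det N_1^*,\dots,\det N_l^*$. Then $B\times\C^l$ acts
on $\hat X$, and $X=\hat X/\C^l$. By Claim 6, the local maps above
continue to a $B$-invariant and $\C^l$-equivariant holomorphic
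submersion
$$f:\hat X\to W=W_1\times\cdots\times W_l.$$
The kernel of $df$ projects isomorphically onto
$\cE_*=\cE_1\cap\dots\cap\cE_l$, where $\cE_*=T$ if $l=0$. From now on,
``equivariant'' refers to $\C^l$ unless another group is named.

\stm{Claim 7.}{A fiber $Y$ of $f$ is a simply connected complex
homogeneous manifold, and $f_0:Y\to F$ is a bundle whose fibers are the
$B$-orbits. There is an equivariant holomorphic principal bundle
$Q\to W$ with $\hat X=Q\times_{G_0}Y$, where $G_0$ is simply connected
and solvable, commutes with $B$, and preserves each $B$-orbit.}

By (2.7), $\Phi=(f_0,f)$ is a submersion whose kernel is tangent to the
$B$-orbits. The metric $g$ and the Chern connections of the $\det N_j$
give a complete metric on $\hat X$, invariant under the cocompact action
of $B\times\C^l$. There is also an invariant metric on $W$; one is
written down in Section 3. So $d\Phi$ has a bounded right inverse, and
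$\Phi$ and $f$ are smooth fiber bundles by Ehresmann's argument. Since
$F\times W$ is simply connected, the fibers of $\Phi$ are connected, and
so they are the $B$-orbits. Since $W$ is $2$-connected, $Y$ is simply
connected.

The $B$-invariant holomorphic vector fields on $Y$ are complete and form
a finite-dimensional space. So the automorphisms of $Y$ commuting with
$B$ form a complex Lie group \cite{Pa}. Let $G$ be its identity
component. By (2.4), the orthogonal projections to $\cE_*$ of the fields
in $\cL(X)$ lift to elements of ${\rm Lie}\,G$. By Claim 3, their values
contain the projection of $\cE_0^\perp$, which is the orthogonal
complement of $\cB$ in $\cE_*$. Thus $B\times G$ is transitive on $Y$,
and $G$ is transitive on $F$.

Lift each coordinate field $\partial/\partial z^a$ of $W$ to the field
on $\hat X$ whose projection to $X$ lies in $\cE_*^\perp$. By (2.4), the
lift has the form
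$\partial/\partial z^a+c_a^\alpha(y,z,\bar z)\,\partial/\partial y^\alpha$,
with real analytic coefficients that are holomorphic in the fiber
coordinates $y$. Replace $\bar z$ by a constant $\bar z_0$. This
operation does not depend on the fiber coordinates. It gives
$B$-invariant holomorphic lifts, which by cocompactness are defined over
a whole neighborhood of $z_0$. Their flows trivialize $f$ near $z_0$,
holomorphically and $B$-equivariantly. As $W$ is simply connected, $f$
is associated with an equivariant principal $G$-bundle, consisting of
$B$-equivariant biholomorphisms $Y\to f^{-1}(z)$.

The image $G'$ of $G$ in ${\rm Aut}\,F$ is semisimple, because its
radical fixes one point of $F$ and hence all points. So
$({\rm Aut}\,F)/G'$ is affine. Each of the above biholomorphisms induces
an automorphism of $F$, and we get an invariant holomorphic map
$W\to({\rm Aut}\,F)/G'$. By Hartogs' theorem, invariant holomorphic
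functions on $W$ are constant. Hence the structure group reduces
equivariantly to the kernel of $G\to G'$.

The Lie algebra $\mathfrak g_0$ of this kernel consists of fields
tangent to the $B$-orbits. Evaluation at $y\in Y$ gives, up to sign, a
homomorphism $e_y:\mathfrak g_0\to\mathfrak b$, and finitely many $e_y$
together are injective. So $\mathfrak g_0$ is solvable. Let $Q$ be the
universal cover of a component of the reduced bundle. Its structure
group is simply connected because $W$ is $2$-connected. This proves
Claim 7.

\vskip 0.2cm
It remains to show that $Q$ is a product. For $d\in\C^l$, let $\cO(d)$
be the trivial line bundle on $W$, with the action whose invariant local
sections are the functions satisfying $Z_j\phi=d_j\phi$. By the standard
\v{C}ech computation, a class in $H^1(W,\cO)$ is uniquely a sum of Laurent
series, one for each $j$ with $q_j=1$, in which exactly the two
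variables of $W_j$ have negative exponents. The weights of these two
variables add up to $1$. Therefore
$$H^1(W,\cO(d))^{\C^l}\neq0\ \Longrightarrow\
d_j\leq-1\hbox{ for some $j$ with }q_j=1.\eqno(2.8)$$
Taking $d=0$, we see that every equivariant principal $\C$-bundle has a
section. The derivatives $a_j$ of this section under the generators of
$\C^l$ are entire functions with $Z_ia_j=Z_ja_i$. They become constant
after we subtract the power series solution $\phi$ of
$\sum Z_j\phi=\sum(a_j-a_j(0))$. Hence, for an equivariant principal
bundle with simply connected group, the line bundle of any character is
some $\cO(d)$, and $d$ is additive in the character.

\stm{Claim 8.}{If $\cO(d)$ is associated with $Q$ by a composition
factor of the adjoint representation, then ${\rm Re}\,d_j\geq0$ whenever
$q_j=1$.}

Let $Q_y$ be the $B$-bundle induced from $Q$ by $e_y$. It covers
$\Phi^{-1}(\{f_0(y)\}\times W)$. Since the $e_y$ embed $\mathfrak g_0$
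in a sum of copies of $\mathfrak b$, it suffices to prove the assertion
for $Q_y$. Put $\mathfrak n=[\mathfrak b,\mathfrak b]$. Every nonzero
weight of $\mathfrak b$ on itself is a sum of weights of
$\mathfrak n/[\mathfrak n,\mathfrak n]$, so we need only consider a
nonzero weight $\chi$ of the latter.

There is a quotient of $\mathfrak b$ whose derived algebra is a line of
weight $\chi$. Dividing also by its center, we get an ideal
$\mathfrak c$ such that $\mathfrak b/\mathfrak c$ is the nonabelian
two-dimensional algebra, with weight $\chi$. Let $\mathcal C\subset\cB$
be the subbundle spanned by $\mathfrak c$. Let $Q'$ be the corresponding
$(\C\ltimes\C)$-bundle.

Restrict everything to a slice $W_j=\C^2\setminus\{0\}$, and write $d$
for $d_j$. The restriction of $Q_y$ maps submersively into a leaf of the
parallel foliation $\mathcal D=\bigcap_{0\leq k\leq l,\,k\neq j}\cE_k$,
with kernel spanned by the lift of $Z_j$. Along this leaf
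$\mathcal D/\mathcal C$ is semipositive. Dividing its pull-back by $B$,
we obtain a bundle $\mathcal T$ on $W_j$ with an invariant semipositive
metric. It is the Atiyah bundle of $Q'$ modulo the lift of $Z_j$, and
its composition factors are
$$\cO(d),\qquad\cO,\qquad TW_j/\C Z_j=\cO(1).$$

If $\cO(a)$ has an invariant semipositive metric, then
${\rm Re}\,a\geq0$. Indeed, minus the logarithm of the norm of the
standard frame is plurisubharmonic, hence bounded above near the origin,
and a real $t$ increases it by $t\,{\rm Re}\,a$. If ${\rm Re}\,a=0$,
this function attains its maximum, so the metric is flat.

Suppose that ${\rm Re}\,d<0$. The reductions of $Q'$ to the first factor
of $\C\ltimes\C$ are the sections of an equivariant affine bundle
modelled on $\cO(d)$. If there is a section, then there is an invariant
one, because $Z_j-d$ is invertible on entire functions. But an invariant
reduction makes $\cO(d)$ an equivariant quotient of $\mathcal T$,
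contrary to the last paragraph. So there is no section, and $d\leq-1$ by
(2.8). Since $\det\mathcal T=\cO(1+d)$ is semipositive, it must be flat.
A semipositive bundle with flat determinant is flat, so
$\mathcal D/\mathcal C$ is flat along a piece of the leaf.

Take a flat frame of its dual and extend it by zero on
$\mathcal D^\perp$. Add the differentials of transverse coordinates for
$\mathcal D$. By (2.4), we obtain along the leaf a holomorphic frame of
the annihilator of $\mathcal C$, consisting of forms $\theta$ of constant
length. By (2.1) and (2.3), $\theta(v)$ is constant along the leaf for
every $v\in\cL$. So if $v$ vanishes at a point $x$ of the leaf, it lies
in $\mathcal C\subset\cE_j$ along the leaf near $x$. The leaf is
transverse to $\cE_j$, so $v$ projects to zero on the leaf space of
$\cE_j$. Thus $\cE_j$ has finite type. This contradiction proves
Claim 8.

\vskip 0.2cm
By Lie's theorem, $G_0$ has a chain of connected normal subgroups
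$G_0\supset G_1\supset\cdots\supset G_m=1$ with successive quotients
$\C$. Suppose that $Q/G_i$ has a section. The obstruction to lifting it
to $Q/G_{i+1}$ lies in $H^1(W,\cO(d))$, with $\cO(d)$ as in Claim 8. The
obstruction does not depend on the section, because
$G_0/G_{i+1}\to G_0/G_i$ has a holomorphic right inverse. So it is
invariant, and it vanishes by (2.8). By induction, $Q\cong W\times G_0$.

Finally, we make the action diagonal. As a complex manifold
$G_0\cong\C^m$, so by Hartogs' theorem the action of $\C^l$ extends to
$\overline W\times G_0$, where $\overline W=\prod\C^{q_j+1}$. Over $W$
the Atiyah bundle of $Q$ has an invariant continuous norm, namely the
maximal length of the associated $B$-invariant vector field along the
fiber of $f$. The group $\sqrt{-1}\,\R^l$ acts unitarily on each factor
of $\overline W$. So the translates of the trivial connection under this
group are bounded on every product of spheres about the origins. By the
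maximum principle they are locally bounded on $\overline W$.

By the theorems of Montel and Markov--Kakutani, the closed convex hull of
these translates contains a holomorphic connection invariant under
$\sqrt{-1}\,\R^l$, and hence under $\C^l$. Transport a point over the
origin along the paths $s\mapsto(s,\dots,s)\cdot z$, $-\infty\leq s\leq0$.
The coefficients of the transport equation are holomorphic in $z$ and
decay exponentially as $s\to-\infty$. So we obtain a holomorphic section
$\gamma$, and invariance of the connection gives
$$t\cdot\gamma(z)=\gamma(t\cdot z)\,\psi(t),$$
where the homomorphism $\psi:\C^l\to G_0$ describes the action over the
origin. Thus $\hat X\cong Y\times W$ with the diagonal action. Since
$X=\hat X/\C^l$, Theorem 1.1 follows.\hfill$\#$

\begin{center}{\large\bf 3. The Proof of the Classification Theorem}\end{center}

\noindent{\bf Proof of Theorem 1.2.} Suppose that $M=X$ is compact and
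has nonnegative bisectional curvature. The group $I$ in the proof of
Claim 6 is then compact, connected and solvable, so $B$ is abelian.
Hence $B$ acts on $Y$ through $G$, and $G$ is transitive on $Y$. Since
$G$ commutes with $B$, all points have the same stabilizer $\Lambda$ in
$B$. So $Y\to F$ is a homogeneous principal bundle with group
$A=B/\Lambda$. The elements of $\mathfrak g_0$ are holomorphic maps
$F\to\mathfrak b$, so they are constant. Therefore $\C^l$ acts on $Y$
through $A$.

Conversely, let $M$ have the stated form. Choose finitely many
$A$-invariant holomorphic vector fields $v_a$ spanning $TY$. Then
$\sum|p(v_a)|^2$ is a $\C^l$-invariant plurisubharmonic Hermitian form
on $T^*Y$.

On a weighted space, define a smooth function $r>0$ by
$\sum r^{-2w_k}|z_k|^2=1$, so that $r(t\cdot z)=|e^t|\,r(z)$. The domain
$$\{(z,t):{\rm Re}\,t+\log r(z)<0\}=\Big\{(z,t):\sum|e^{w_kt}z_k|^2<1\Big\}$$
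has Levi pseudoconvex boundary. Hence $\log r$ is plurisubharmonic. It
follows that
$$\sum_kr^{2w_k}|p_k|^2,\qquad p=\sum p_k\,dz_k,$$
is plurisubharmonic on the cotangent bundle. It is also invariant under
$\C$.

The sum of these forms is a positive definite, invariant and
plurisubharmonic Hermitian form on $T^*(Y\times W)$. The covectors that
annihilate the $\C^l$-orbits form a holomorphic subbundle, which is the
pull-back of $T^*M$. The restriction of the form to this subbundle
descends to $T^*M$, and by (2.1) the dual metric has nonnegative
bisectional curvature. This proves Theorem 1.2.\hfill$\#$

\end{document}
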